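\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amssymb,amsfonts,theorem}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
{\theorembodyfont{\rmfamily} \newtheorem{rem}[theo]{Remark}}
{\theorembodyfont{\rmfamily} \newtheorem{con}[theo]{Conjecture}}

\newcommand{\D}{{\sf D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill $\Box$\medskip}
\numberwithin{equation}{section}

\begin{document}
\title{Untwisting Derived Equivalences}
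\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a structure theorem for the compact complex manifolds which
are Fourier-Mukai partners of a projective manifold, when both sides
carry arbitrary holomorphic gerbes. The algebraic reduction of such a
partner is always an almost holomorphic fibration in abelian
varieties. The gerbe on the projective side is topologically torsion
if and only if the partner is bimeromorphic to a K\"ahler manifold and
its gerbe is topologically torsion. In that case the equivalence can
be deformed, by regluing, to an equivalence of Moishezon manifolds
with torsion gerbes. This is a converse to the dualities of
Donagi-Pantev and Ben-Bassat. It holds in every dimension and for
every kernel, and no fibration is assumed to exist.
\end{abstract}

\tableofcontents

\section{Introduction}

The derived category of a compact complex manifold knows whether the
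manifold is algebraic. To\"en and Vaqui\'e \cite{TV} showed that it is
saturated exactly when the manifold is Moishezon, so a Fourier-Mukai
partner of a projective manifold is again Moishezon. The situation
changes when sheaves are twisted by a holomorphic gerbe of infinite
order. A gerbe on a projective K3 surface can be equivalent to a K3
surface which is not algebraic. A gerbe on a product of elliptic
curves can be equivalent to a Kodaira surface, which is not even
K\"ahler. The question behind this paper is, {\it How far from
algebraic geometry can a twisted derived equivalence lead?}

Both examples are produced by one mechanism. One starts with an
algebraic equivalence between two torus fibrations, cuts it along a
cover of the base, and glues it back differently. Line bundles on one
side then correspond to translations on the other. We show that the
main features of these examples are forced. The terminology in the
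following statement is explained in section \ref{sec:notation}. Its
three parts are proven as Theorems \ref{theo:abelian},
\ref{theo:kahler} and \ref{theo:untwist}.

\begin{theo}\label{theo:main}
Let $X$ be a complex projective manifold and $Y$ a compact complex
manifold. Let $\alpha\in H^2(X,\cO^\times)$ and $\beta\in
H^2(Y,\cO^\times)$ be arbitrary, and let
\[
\Phi:\D(Y,\beta)\to\D(X,\alpha)
\]
be a Fourier-Mukai equivalence.
\begin{enumerate}
\item The algebraic reduction of $Y$ is almost holomorphic, and its
general fiber is an abelian variety. Over a dense Zariski open subset
of the base, $Y$ is an analytic torsor under an abelian scheme.
\item The gerbe $\alpha$ is topologically torsion if and only if $Y$
is bimeromorphic to a K\"ahler manifold and $\beta$ is topologically
torsion.
\item If $\alpha$ is topologically torsion, regluing $Y$ along a
finite open cover deforms $\Phi$ to a holomorphic family of
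equivalences
\[
\Phi_t:\D(Y_t,\beta_t)\to\D(X,\alpha_t)
\]
over a ball. For a dense set of $t$, the manifold $Y_t$ is Moishezon
and $\alpha_t,\beta_t$ are torsion.
\end{enumerate}
\end{theo}

The exchange of Tate-Shafarevich twists and gerbes under a derived
equivalence appears in C\u{a}ld\u{a}raru's work \cite{Cal}. Donagi and
Pantev \cite{DP} extended it to gerbes of infinite order and
non-algebraic genus one fibrations. Ben-Bassat \cite{BB} proved their
conjectures by a general method for twisting relative equivalences.
Recent instances with higher dimensional fibers can be found in
\cite{HS}, and the role of the Kodaira surface in mirror symmetry is
discussed in \cite{Ab}. These works begin with a fibration and
construct an equivalence. Here we begin with an equivalence and
construct the fibration. Part 3 is a convergent statement, for a
special class of directions, of the kind studied infinitesimally by
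Toda \cite{Toda}; see also \cite{Kur}.

The kernel of $\Phi$ is an arbitrary complex, and a gerbe of infinite
order has no twisted vector bundles with which to resolve it. So the
usual construction of moduli spaces is unavailable. Our substitute is
Proposition \ref{prop:key}. It says that $Y$ is algebraic relative to
any compact family of twisted complexes on $X$ with large enough
supports. Applying it to $Y$ itself gives part 1. Applying it to a
K\"ahler family of twisted line bundles, built by Ben-Bassat's method,
gives part 2.

Several ingredients are borrowed. The use of algebraic covering
families is in the spirit of Campana \cite{Cam}. Lemma
\ref{lem:homog} is a geometric form of the binding group argument of
model theory, as in \cite{MP}. Passing from a small twist to a
multiple of it is a familiar device in the study of K\"ahler torus
fibrations; see \cite{Lin}.

The last section lists what we have not been able to prove.

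\section{Notation and Conventions}\label{sec:notation}

\subsection{Basic Information}

We work in the analytic category. Manifolds are connected, and
varieties are reduced and irreducible. A point is {\it general} if it
lies outside a proper closed analytic subset, and {\it very general}
if it lies outside countably many of them. A {\it fibration} is a
surjective map of compact manifolds with connected fibers. If $V\to M$
is a fibration and $M'\to M$ is a surjection from a variety, the {\it
main component} of $V\times_M M'$ is the unique component dominating
$M'$.

A map of compact spaces is {\it projective} if it has a relatively
ample line bundle. Finite maps are projective, and we take all
resolutions to be projective. A manifold projective over a compact
K\"ahler manifold is K\"ahler. A compact manifold which is
meromorphically dominated by a compact K\"ahler manifold is
bimeromorphic to one \cite{Var}.

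We use Grauert's theorem, generic flatness and generic base change
freely. In particular, if $Q$ is projective and $T$ is a compact
variety, a closed analytic subset of $Q\times T$ defines a meromorphic
map $T\dashrightarrow\Hilb(Q)$.

The {\it algebraic reduction} of a compact manifold $Y$ is represented
by a modification $\mu:\tY\to Y$ and a fibration $f:\tY\to B$ onto a
projective manifold. Every meromorphic map from $Y$ to a projective
variety factors through $B$. The reduction is {\it almost holomorphic}
if $\mu$ is an isomorphism near the general fiber of $f$. We count a
point as an abelian variety.

A gerbe is an $\cO^\times$-gerbe, denoted by its class in
$H^2(\cO^\times)$. We write $\exp$ for the map $H^2(\cO)\to
H^2(\cO^\times)$ of the exponential sequence. A gerbe is {\it
topologically torsion} if its image in $H^3(\QQ)$ vanishes.
Equivalently, it has the form $\alpha_0\exp(b)$ with $\alpha_0$
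torsion. The gerbe $\exp(b)$ is torsion exactly when $b$ comes from
$H^2(\QQ)$. A torsion gerbe on a projective manifold is algebraic, so
by Gabber's theorem \cite{dJ} it has a nonzero twisted vector bundle.

\subsection{Kernels}

We write $\D(X,\alpha)$ for the derived category of $\alpha$-twisted
complexes with bounded coherent cohomology. On a manifold such
complexes are perfect, so their supports commute with pullback and
tensor product. Operations on complexes are derived.

A {\it Fourier-Mukai equivalence} is the transform with a kernel
\[
\cP\in\D(X\times Y,\alpha\boxtimes\beta^{-1})
\]
which is invertible under convolution. From now on $X$, $Y$, $\alpha$,
$\beta$ and $\cP$ are as in Theorem \ref{theo:main}, and
$\cP_y=\Phi(\cO_y)$ is the restriction of $\cP$ to $X\times\{y\}$. The
support of $\cP$ surjects onto both factors, and
\begin{equation}\label{eqn:orth}
R\operatorname{Hom}(\cP_y,\cP_{y'})\neq 0 \iff y=y'.
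\end{equation}
The inverse kernel is isomorphic to both adjoint kernels,
$\cP^\vee\otimes\omega_X[\dim X]$ and $\cP^\vee\otimes\omega_Y[\dim
Y]$. Hence $X$ and $Y$ have the same dimension $n$, and
\begin{equation}\label{eqn:serre}
\cP\otimes\omega_X\cong\cP\otimes\omega_Y.
\end{equation}

\section{Basic Techniques}

\subsection{Gerbes on Supports}

\begin{lem}\label{lem:torsion}
Let $E$ be a $\gamma$-twisted complex on a manifold, and let $W$ be a
compact manifold mapping into $\supp E$. Then $\gamma|_W$ is torsion.
If $W$ maps into $\supp\cP$, then $\alpha\beta^{-1}$ and
$\omega_X\otimes\omega_Y^{-1}$ are both torsion on $W$.
\end{lem}

\pf Some cohomology sheaf $\mathcal H$ of $E|_W$ has rank $r>0$. The
double dual of $\Lambda^r\mathcal H$ is a $\gamma^r$-twisted line
bundle, so $\gamma^r|_W$ is trivial. For $E=\cP$, equation
(\ref{eqn:serre}) gives $\mathcal H\otimes\omega_X\cong\mathcal
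H\otimes\omega_Y$, and we take determinants. \qed

\begin{lem}\label{lem:hodge}
Let $K\subset H^2(X,\QQ)$ consist of the classes which vanish on
$\supp\cP_y$ for every $y\in Y$. Then $K$ is a Hodge substructure. If
$\alpha$ is topologically torsion, then $\alpha=\alpha_0\exp(b)$ with
$\alpha_0$ torsion and $b\in K^{0,2}$.
\end{lem}

\pf A rational class on $X$ vanishes on a closed algebraic subset if
and only if it vanishes on resolutions of its components
\cite[Proposition 8.2.7]{Del}. Finitely many $y$ suffice to cut out
$K$. Thus $K$ is the kernel of $\nu^*$ for a map $\nu:W\to X$, where
$W$ is a finite disjoint union of projective manifolds, each mapping
into some $\supp\cP_y$. This proves the first claim.

Write $\alpha=\alpha_1\exp(b_1)$ with $\alpha_1$ torsion. By Lemma
\ref{lem:torsion}, $\nu^*b_1=c^{0,2}$ for some $c\in H^2(W,\QQ)$. The
image of $\nu^*$ is a direct summand of the polarizable Hodge
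structure $H^2(W,\QQ)$. Projecting onto it, we may assume that
$c=\nu^*c'$ with $c'$ rational. Now take $b=b_1-(c')^{0,2}$. \qed

\subsection{Generators}

Fix a very ample line bundle $\cO(1)$ on $X$. By GAGA, the untwisted
category $\D(X)$ is the algebraic one. It is generated, as a thick
subcategory, by $\cO,\dots,\cO(n)$ \cite{Orl}. Thomason showed that a
thick tensor ideal of $\D(X)$ which contains an object $A$ contains
every object supported in $\supp A$ \cite[Lemma 3.14]{Tho}. We need a
twisted version of this.

\begin{lem}\label{lem:generate}
Let $N,E\in\D(X,\alpha)$ with $\supp E\subset\supp N$. Then $E$ lies
in the thick subcategory $\mathcal T$ generated by $N,\dots,N(n)$.
\end{lem}

\pf The category $\mathcal T$ is stable under tensoring with $\D(X)$.
Hence the objects $A\in\D(X)$ with $E\otimes A\in\mathcal T$ form a
thick tensor ideal. It contains $N\otimes N^\vee$, because $E\otimes
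N^\vee$ is untwisted. So it contains every $A$ supported in $\supp N$.

Choose homogeneous equations which cut out $\supp N$ as a set. After
replacing them by powers, each one acts as zero on $E$. If $A$ is
their Koszul complex, then $E$ is a summand of $E\otimes A\in\mathcal
T$. \qed

\subsection{Presentations of Gerbes}\label{ssec:present}

Let $b$ be a $\bar\partial$-closed $(0,2)$-form, and suppose that
$b=\bar\partial a_i$ on open sets $X_i$. Let $L_{ij}(b)$ be the
trivial smooth line bundle on $X_i\cap X_j$ with holomorphic structure
$\bar\partial+2\pi\sqrt{-1}\,(a_i-a_j)$. Then $L_{ij}\otimes
L_{jk}=L_{ik}$. With a suitable sign convention, these bundles present
the gerbe $\exp(b)$ on $\bigcup X_i$ in the sense of \cite{BB}. A
twisted sheaf there is a collection of sheaves $E_i$ on $X_i$ with
compatible isomorphisms
\[
E_i\otimes L_{ij}(b)\cong E_j.
\]
If $b$ varies in a finite dimensional vector space, we choose the
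$a_i$ linearly in $b$. The $L_{ij}(b)$ then depend holomorphically on
$b$ and are trivial for $b=0$.

\section{Constructing Meromorphic Maps From Generators}

We will use the following lemma of Ringel \cite[1.2]{Rin}. Let
$H_1,\dots,H_l$ be objects of an abelian category such that every
nonzero morphism $H_i\to H_j$ is an isomorphism. Then the iterated
extensions of the $H_i$ form a full subcategory closed under kernels,
cokernels and extensions.

\begin{prop}\label{prop:key}
Let $S$ be a compact manifold with a gerbe $\gamma$, and let
$N\in\D(X\times S,\alpha\boxtimes\gamma)$. Let $T\subset S\times Y$ be
a closed subvariety dominating $S$, such that
\[
\supp\cP_y\subset\supp N_s \qquad\text{for general } (s,y)\in T.
\]
Then there is a compact manifold $M$, projective over $S$, with a
dominant meromorphic map $M\dashrightarrow T$ over $S$.
\end{prop}

\pf {\it Step 1: a minimal covering family.} A covering family will
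mean a fibration $g:V\to M$, a projective map $M\to S$, and a
surjection $a:V\to T$ over $S$. Resolution and Stein factorization of
$T\to S$ give one. Call a covering family minimal if $d=\dim V-\dim M$
is as small as possible.

Let $V\to M$ be minimal and let $M'\to M$ be a projective surjection
from a variety. Resolving $M'$ and the main component of $V\times_M
M'$ gives another minimal family, which we call a base change.
Minimality also implies:
\begin{itemize}
\item[(A)] If $D\subset V\times_M M'$ is a subvariety whose general
fiber over its image in $M'$ has dimension less than $d$, then $D$
does not dominate $T$.
\end{itemize}
Otherwise resolution and Stein factorization would turn $D$ into a
covering family with smaller fibers.

It suffices to find a minimal family for which $a$ is constant on the
general fiber of $g$, since $a$ then descends meromorphically to $M$.

\medskip
{\it Step 2: simple sheaves.} For $E\in\D(X,\alpha)$ put
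\[
\Psi(E)=Rp_{Y*}R\sHom(E,\cP)\in\D(Y,\beta^{-1}).
\]
This is a contravariant exact functor. By (\ref{eqn:orth}), the
support of $\Psi(\cP_y)$ is $\{y\}$. Applying the same formula to
$N\oplus\dots\oplus N(n)$ gives a twisted complex $G$ on $S\times Y$.
Its restriction to $\{s\}\times Y$ is $\bigoplus_j\Psi(N_s(j))$.

Given a minimal family, filter the cohomology sheaves of $a^*G$ so
that each graded piece is either torsion or torsion free. The number
of nonzero torsion free pieces is at most the sum of the ranks, which
does not depend on the family. Choose the minimal family and the
filtrations so that this number is as large as possible. Call these
pieces $H_1,\dots,H_l$. A filtration pulls back, at the general point,
to any base change. Therefore:
\begin{itemize}
\item[(B)] After any base change, $H_i$ has no coherent subsheaf of
rank strictly between $0$ and $\operatorname{rk}H_i$.
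\end{itemize}

Consider the locus in $V$ where some torsion piece is nonzero or some
$H_i$ is not locally free. Each of its components either misses the
general fiber $F$ of $g$ or, by (A), does not dominate $T$. So there
is a proper closed subset $\Sigma_0\subset T$ such that this locus
meets a general $F$ only inside $a^{-1}(\Sigma_0)$. For general $F$
the sheaves $H_i|_F$ are torsion free.

\medskip
{\it Step 3: morphisms on a fiber.} Let $\Sigma\subset T$ be a proper
closed subset, $\mathcal I$ the ideal of $a^{-1}(\Sigma)$, and
$k\geq0$. We claim:
\begin{itemize}
\item[(C)] There is a proper closed subset $\Sigma^{(k)}\subset T$
such that, for general $F$, every nonzero morphism
\[
(\mathcal I^k\otimes H_i)|_F\to H_j|_F
\]
is an isomorphism outside $a^{-1}(\Sigma^{(k)})$.
\end{itemize}
Fix $i$ and $j$. The sheaf $\mathcal K=g_*\sHom(\mathcal I^k\otimes
H_i,H_j)$ is coherent and untwisted. Its general fiber is the space of
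morphisms in question, so we may assume that it has positive rank. The
lines in its general fibers form a dense open subset of a variety $M'$
projective over $M$. Over this subset there is a tautological
morphism, defined up to a line bundle, which extends meromorphically
to $V\times_M M'$. The locus where it is not an isomorphism therefore
has analytic closure.

Let $D$ be a component of this closure which dominates $M$, and let
$M''\subset M'$ be its image. Suppose that the general fiber of $D\to
M''$ is all of $F$. After base change to $M''$ we then have a morphism
which has positive generic rank, since $H_j|_F$ is torsion free, but
which is not generically invertible. Its kernel or its image
contradicts (B). So the general fiber of $D\to M''$ has dimension less
than $d$, and by (A) the image of $D$ in $T$ is a proper subset. The
union of these images, over all $D$, $i$ and $j$, is the required
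$\Sigma^{(k)}$.

\medskip
{\it Step 4: conclusion.} Choose a countable collection $\mathcal S$
of proper closed subsets of $T$ which contains $\Sigma_0$ and is
closed under finite unions and all operations
$\Sigma\mapsto\Sigma^{(k)}$. Let $v\in V$ be very general, let $F$ be
the fiber through $v$, and write $a(v)=(s,y)$. Then $a(v)$ lies in no
member of $\mathcal S$, statement (C) holds on $F$ for all
$\Sigma\in\mathcal S$ and all $k$, and $\supp\cP_y\subset\supp N_s$.

Let $\mathcal A$ be the quotient of the category of
$\beta^{-1}$-twisted coherent sheaves on $F$ by the Serre subcategory
of sheaves supported in some $a^{-1}(\Sigma)$ with $\Sigma\in\mathcal
S$. Every morphism $H_i|_F\to H_j|_F$ in $\mathcal A$ is represented
by a morphism as in (C), so it is zero or invertible. By Ringel's
lemma, the complexes on $F$ whose cohomology sheaves are iterated
extensions of the $H_i|_F$ in $\mathcal A$ form a thick subcategory.

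By Step 2, this subcategory contains $\Psi(N_s(j))|_F$ for $0\leq
j\leq n$. By Lemma \ref{lem:generate}, it contains $\Psi(\cP_y)|_F$.
The support of the last complex is the preimage of $y$ in $F$. If
$a|_F$ were not constant, its cohomology sheaves would have rank zero.
An iterated extension of the $H_i|_F$ of rank zero is zero in
$\mathcal A$. The support would then lie in some $a^{-1}(\Sigma)$ with
$\Sigma\in\mathcal S$, although it contains $v$. Hence $a$ is constant
on very general fibers, and so on general fibers. \qed

When $S$ is a point we obtain a twisted form of the consequence of
\cite{TV} recalled in the introduction.

\begin{cor}\label{cor:moishezon}
The gerbe $\alpha$ is torsion if and only if $Y$ is Moishezon and
$\beta$ is torsion.
\end{cor}

\pf Suppose that $\alpha$ is torsion. Apply Proposition \ref{prop:key}
with $S$ a point, $T=Y$, and $N$ a twisted vector bundle. Then $Y$ is
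dominated by a projective manifold, so it is Moishezon. The components
of $\supp\cP$ are now Moishezon. Hence there is a projective manifold
$W\to\supp\cP$ which is generically finite and surjective over $Y$. By
Lemma \ref{lem:torsion}, $\beta|_W$ is torsion. A $\beta$-twisted
vector bundle on $W$ pushes forward to a twisted sheaf of positive
rank on $Y$, so $\beta$ is torsion. For the converse, exchange $X$ and
$Y$ in the last argument. \qed

\section{The Structure of a Partner}

Let $\mu:\tY\to Y$ and $f:\tY\to B$ represent the algebraic reduction
of $Y$. The support of $\cP$ defines a meromorphic map
$Y\dashrightarrow\Hilb(X)$, which factors through $B$. So for general
$y$ the set
\begin{equation}\label{eqn:supports}
Z_p=\supp\cP_y
\end{equation}
depends only on $p=f(y)$.

\subsection{The Algebraic Reduction}

Let $S\to B$ be a surjection from a compact manifold, and let $T$ be
the main component of $S\times_B\tY$. By a {\it family of projective
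models} we mean a meromorphic map $\iota:T\dashrightarrow\PP^m$ such
that, for general $s\in S$, the induced map
$\iota_s:F\dashrightarrow\PP^m$ on the corresponding fiber of $f$ is
bimeromorphic onto its image.

\begin{lem}\label{lem:models}
A family of projective models exists.
\end{lem}

\pf Take $S=\tY$, and let $N$ be the pullback of $\cP$. By
(\ref{eqn:supports}), Proposition \ref{prop:key} applies to the image
of $T$ in $S\times Y$. It gives a dominant map $M\dashrightarrow T$,
with $M$ embedded in $\PP(\mathcal F)$ for a coherent sheaf $\mathcal
F$ on $S$. Replace $S$ by a smooth compactification, projective over
$S$, of the generic frame bundle of $\mathcal F$. Then $M$ becomes
bimeromorphic over $S$ to a subvariety of $\PP^r\times S$.

The graph of $M\dashrightarrow T$ is now a subvariety of $\PP^r\times
T$, and so defines a map $T\dashrightarrow\Hilb(\PP^r)$. For general
$s$, distinct general points of $F$ have distinct fibers in
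$M_s\subset\PP^r$. Thus this map is generically injective on $F$. We
compose it with a projective embedding of its image. \qed

\begin{lem}\label{lem:homog}
Let $\iota$ be a family of projective models and $T^\circ\subset T$ a
dense Zariski open set. Let $E\subset\tY$ be empty or a prime divisor
dominating $B$. For general points $y,y'$ of a general fiber $F$,
there are $(s,y),(s',y')\in T^\circ$ such that
\[
\iota_s(F)=\iota_{s'}(F),\qquad
\iota_s(E\cap F)=\iota_{s'}(E\cap F),\qquad
\iota_s(y)=\iota_{s'}(y').
\]
\end{lem}

\pf The map $\iota_s$ is defined at the general points of the divisor
$E\cap F$. So we have a meromorphic map
\[
c:T\dashrightarrow\Hilb(\PP^m)\times\Hilb(\PP^m)\times\PP^m,\qquad
(s,y)\mapsto\big(\iota_s(F),\iota_s(E\cap F),\iota_s(y)\big).
\]
We may assume that $c$ is holomorphic on $T^\circ$. Let $C$ be the
closure of the set of pairs $(y,c(s,y))$ with $(s,y)\in T^\circ$. It
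is a compact variety, and this set contains a dense Zariski open
subset of it. For general $y$, the values $c(s,y)$ therefore contain a
dense Zariski open subset of the fiber $C_y$.

Now $y\mapsto C_y$ is a meromorphic map from $Y$ to a Hilbert scheme,
so it factors through $B$. Hence $C_y=C_{y'}$, and the two dense open
subsets meet. \qed

\begin{theo}\label{theo:abelian}
The algebraic reduction of $Y$ is almost holomorphic, and its general
fiber is an abelian variety. Over a dense Zariski open subset of $B$,
it is an analytic torsor under an abelian scheme.
\end{theo}

\pf Let $F$ be a general fiber of $f$, lying over $p$. It is Moishezon
by Lemma \ref{lem:models}. For $x\in Z_p$, the manifold $\{x\}\times
F$ maps into $\supp\cP$. By Lemma \ref{lem:torsion},
$\mu^*\omega_Y|_F$ is torsion. Since
\begin{equation}\label{eqn:adjunction}
\omega_F=\mu^*\omega_Y(R)|_F,
\end{equation}
where $R\geq0$ is the ramification divisor of $\mu$, some power of
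$\omega_F$ has a section. So $F$ is not uniruled.

Hanamura's theorem \cite[Theorems 2.1 and 2.2]{Han} now gives a smooth
projective model $A$ of $F$ for which $\Aut^0(A)$ is an abelian
variety and is a normal subgroup of countable index in the group of
birational self-maps. Apply Lemma \ref{lem:homog} with $E$ empty, and
with $T^\circ$ so small that the $\iota_s$ are isomorphisms onto their
images there. For general $y,y'$, the birational map
$\iota_{s'}^{-1}\iota_s$ takes $y$ to $y'$. If $\Aut^0(A)$ had no
dense orbit, the pairs related by a given coset would lie in a proper
subvariety of $A\times A$. Countably many of these cannot contain all
general pairs. So $\Aut^0(A)$ has a dense orbit. This orbit is
compact, and therefore $A$ is an abelian variety. The Albanese map
$h:F\to A$ is a bimeromorphic morphism.

Next we improve $\iota$. The images $\iota_s(F)$ are the general
members of an algebraic family over a subvariety of $\Hilb(\PP^m)$.
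Its geometric generic fiber is birational to an abelian variety. The
birational map and a projective embedding of the abelian variety are
defined over a generically finite cover of the parameter space. After
the corresponding base change of $S$, we may assume that each general
$\iota_s$ is $h$ followed by an embedding of $A$.

Suppose that a prime divisor $E\subset\tY$ dominates $B$. Then
$D=h(E\cap F)$ is a nonempty proper closed subset of $A$. By Lemma
\ref{lem:homog}, any two general points of $A$ are related by an
automorphism of the variety $A$ which preserves $D$. But these
automorphisms form countably many cosets of the group of translations
preserving $D$, and that group is a proper closed subgroup of $A$.
This is a contradiction.

So no divisor of $\tY$ dominates $B$. In particular $R$ misses $F$.
Since $Y$ is smooth, $\mu$ is an isomorphism outside $R$, and the
reduction is almost holomorphic. By (\ref{eqn:adjunction}), $\omega_F$
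is torsion. The ramification divisor of $h$ must then vanish, so
$F\cong A$.

Over a dense Zariski open set $B^\circ$, the map $f$ is thus a torsor
under the family of translation groups of its fibers. As $s$ varies
over a general point of $B$, the class of $\iota_s^*\cO(1)$ takes
finitely many values. After shrinking $B^\circ$ these values are
permuted by monodromy, and their sum polarizes the family. A polarized
holomorphic family of abelian varieties over an algebraic base is
algebraic, by Borel's theorem \cite{Bor}. \qed

\subsection{The K\"ahler Condition}

To use Proposition \ref{prop:key} again, we need a family of twisted
sheaves with a K\"ahler parameter space.

\begin{prop}\label{prop:picard}
Let $\pi:\cZ\to C$ be a fibration of projective manifolds which has a
rational section and is smooth outside a simple normal crossing
divisor. Let $b\in H^2(\cZ,\cO)$ vanish on the general fiber. Then
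there are
\begin{itemize}
\item a compact K\"ahler manifold $S$ with a gerbe $\gamma$ and a
surjection $S\to C$,
\item a resolution $W$ of the main component of $\cZ\times_C S$, and
\item an $\exp(b)\boxtimes\gamma$-twisted line bundle on $W$.
\end{itemize}
\end{prop}

\pf Under our hypotheses $R^2\pi_*\cO$ is locally free \cite[Theorem
2.6]{Kol}. So $b$ vanishes on $\pi^{-1}(U_i)$ for a finite Stein cover
$\{U_i\}$ of $C$. For $t\in\CC$, let $L_{ij}^t=L_{ij}(tb)$ be the line
bundles of section \ref{ssec:present}.

Let $\overline M$ be the closure of the $\operatorname{Pic}^0$ of the
smooth fibers in Simpson's relative moduli space of semistable
sheaves. This moduli space is projective over $C$, and it universally
corepresents the moduli functor in the analytic category as well
\cite[\S\S1, 5]{Sim}. Tensoring with the topologically trivial bundle
$L^t_{ij}$ preserves all Hilbert polynomials, and hence semistability.
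It therefore defines automorphisms $g_{ij}^t$ of $\overline
M|_{U_{ij}}$. They are holomorphic in $t$ and satisfy the cocycle
condition.

Let $M$ be the functorial resolution of $\overline M$, and $W_0$ the
functorial resolution of the main component of $\cZ\times_C M$. Such
resolutions commute with smooth analytic maps \cite{Wlo}, so the
$g^t_{ij}$ lift to both. Regluing along them gives holomorphic
families of compact manifolds $M_t$ and $W_t$, with maps
$W_t\to\cZ\times_C M_t$. The projection $q:W_0\to M$ is a fibration.

The rational section gives a Poincar\'e bundle over a dense Zariski
open set $C^\circ$ on which $\pi$ is smooth. Extend it to a line
bundle $\mathcal L$ on the projective manifold $W_0$. On
$W_0|_{U_{ij}}\times\CC$ consider
\[
\mathcal M_{ij}=(g_{ij}^t)^*\mathcal L\otimes\mathcal L^{-1}
\otimes(L_{ij}^t)^{-1}.
\]
We claim that $\mathcal M_{ij}$ is pulled back from
$M|_{U_{ij}}\times\CC$. Over $C^\circ$ it is trivial on the fibers of
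$q$, so the claim holds there. Let $\mathcal N$ be the line bundle
$(q_*\mathcal M_{ij})^{\vee\vee}$. Then $\mathcal M_{ij}\cong
q^*\mathcal N\otimes\cO(D)$ for a divisor $D$ lying over $C\setminus
C^\circ$. Any such divisor has the form $D_0\times\CC$. Since
$\mathcal M_{ij}$ is trivial at $t=0$, the bundle $\cO(D_0)$ is pulled
back from $M|_{U_{ij}}$. This proves the claim.

For each $t$ we thus have line bundles $A_{ij}$ and isomorphisms
\[
\mathcal L\otimes L_{ij}^t\otimes q^*A_{ij}\cong(g_{ij}^t)^*\mathcal L.
\]
Composing these over triple overlaps, and using $q_*\cO=\cO$, gives
associative isomorphisms $A_{ij}\otimes(g_{ij}^t)^*A_{jk}\cong
A_{ik}$. So the $A_{ij}$ present a gerbe $\gamma_t$ on $M_t$, and the
copies of $\mathcal L$ form an $\exp(tb)\boxtimes\gamma_t$-twisted
line bundle $\mathcal L_t$ on $W_t$.

The manifold $M_0=M$ is projective. By the stability theorem of
Kodaira and Spencer \cite{KS}, $M_t$ is K\"ahler for $t=1/k$ with $k$
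large. Take $S=M_t$, $W=W_t$, $\gamma=\gamma_t^k$, and the twisted
line bundle $\mathcal L_t^{\otimes k}$. \qed

\begin{theo}\label{theo:kahler}
The gerbe $\alpha$ is topologically torsion if and only if $Y$ is
bimeromorphic to a K\"ahler manifold and $\beta$ is topologically
torsion.
\end{theo}

\pf Suppose that $\alpha$ is topologically torsion, and write
$\alpha=\alpha_0\exp(b)$ as in Lemma \ref{lem:hodge}. The sets $Z_p$
form an algebraic family over an open subset of $B$. So there are a
generically finite surjection $C\to B$ and finitely many fibrations
$\pi_j:\cZ_j\to C$ of projective manifolds, with maps $\cZ_j\to X$,
whose general fibers resolve the components of $Z_p$. After a further
base change and modification, each $\pi_j$ has a rational section and
is smooth outside a simple normal crossing divisor. The class $b$
vanishes on the general fibers because $b\in K^{0,2}$.

Proposition \ref{prop:picard} gives K\"ahler manifolds $S_j\to C$ and
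twisted line bundles on manifolds $W_j$. Push these forward to
$X\times S_j$ and tensor with an $\alpha_0$-twisted vector bundle on
$X$. We obtain families $N_j$ of $\alpha$-twisted sheaves, whose
general members have the components of $Z_p$ as supports.

Let $S$ be a resolution of a component of the fiber product of the
$S_j$ over $C$ which dominates $C$. It is K\"ahler. Let $N$ be the sum
of the pullbacks of the $N_j$ to $X\times S$. Then $\supp N_s=Z_p$ for
general $s$ over $p$. So Proposition \ref{prop:key} applies to the
image $T\subset S\times Y$ of the main component of $S\times_B\tY$.
The resulting manifold $M$ is projective over $S$, hence K\"ahler, and
it dominates $Y$. Therefore $Y$ is bimeromorphic to a K\"ahler
manifold.

It remains to show that, when $Y$ is bimeromorphic to a K\"ahler
manifold, $\alpha$ is topologically torsion if and only if $\beta$ is.
Every subvariety of $X\times Y$ is then the image of a compact
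K\"ahler manifold. Choose such a manifold $W\to\supp\cP$ which
surjects onto $Y$. By Lemma \ref{lem:torsion}, $\alpha$ and $\beta$
have the same class in $H^3(W,\QQ)$. Pullback along a surjection from
a compact K\"ahler manifold is injective on rational cohomology. So if
$\alpha$ is topologically torsion, then $\beta$ is too. For the
converse, choose $W$ surjecting onto $X$. \qed

\begin{rem}
The proof that $Y$ is bimeromorphic to a K\"ahler manifold uses no
property of $\cP$ other than (\ref{eqn:orth}). So it also applies to
fully faithful Fourier-Mukai functors. The word ``bimeromorphic''
cannot be dropped, even without gerbes. Flopping one $(-1,-1)$-curve
in a projective threefold gives an equivalence \cite{BO}, and the
result need not be K\"ahler.
\end{rem}

\subsection{Untwisting the Equivalence}

In \cite{BB} an equivalence is reglued along a cover of a common base.
Our $\Phi$ need not be relative over any base. We use instead a cover
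of $Y$, together with neighborhoods of the corresponding supports in
$X$.

\begin{lem}\label{lem:open}
Let $U$ be a manifold and $\mathcal Q\in\D(X\times U,\alpha\boxtimes
1)$, with $\mathcal Q_{u_0}\cong\cP_{y_0}$. After shrinking $U$ around
$u_0$ and trivializing $\beta$ near $y_0$, there is a unique
holomorphic map $g:U\to Y$ with $\mathcal Q\cong(1\times g)^*\cP$.
\end{lem}

\pf Convolving with the inverse kernel gives a complex on $Y\times U$
whose fiber at $u_0$ is $\cO_{y_0}$. Near $u_0$ it is therefore a
sheaf, finite and flat of length one over $U$. Such a sheaf is locally
the structure sheaf of a graph. Convolving back gives the isomorphism,
and uniqueness follows from (\ref{eqn:orth}). \qed

\begin{theo}\label{theo:untwist}
Suppose that $\alpha$ is topologically torsion, and let $K$ be as in
Lemma \ref{lem:hodge}. There are a ball $\Delta\subset K^{0,2}$ around
$0$, a proper submersion $\mathcal Y\to\Delta$ obtained by regluing a
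finite cover of $Y$, a gerbe on $\mathcal Y$, and a twisted complex on
$X\times\mathcal Y$, with the following properties. At $t=0$ they
restrict to $Y$, $\beta$ and $\cP$. For each $t\in\Delta$ they define
a Fourier-Mukai equivalence
\[
\D(Y_t,\beta_t)\to\D(X,\alpha\exp(t)).
\]
For a dense set of $t$, the manifold $Y_t$ is Moishezon and both
gerbes are torsion.
\end{theo}

\pf The space $K$ vanishes on $\supp\cP_y$, and hence on a
neighborhood of it. By compactness we can choose a finite open cover
$\{Y_i\}$ of $Y$ trivializing $\beta$, and open sets $X_i\subset X$,
such that
\[
K|_{X_i}=0,\qquad \supp\cP_y\subset X_i\quad\text{for } y\in Y_i.
\]
Every $t\in K^{0,2}$ vanishes in $H^2(X_i,\CC)$, and so in
$H^2(X_i,\cO)$. Section \ref{ssec:present} gives line bundles
$L_{ij}(t)$ on $X_i\cap X_j$.

For $y\in Y_i\cap Y_j$ the complex $\cP_y\otimes L_{ij}(t)$ extends by
zero to $X$, and it equals $\cP_y$ at $t=0$. By Lemma \ref{lem:open}
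there is a holomorphic map $g_{ij}$, defined near $(Y_i\cap
Y_j)\times\{0\}$, such that
\begin{equation}\label{eqn:reglue}
\cP_y\otimes L_{ij}(t)\cong\cP_{g_{ij}(y,t)},\qquad g_{ij}(y,0)=y.
\end{equation}
By uniqueness, $g_{jk}(g_{ij}(y,t),t)=g_{ik}(y,t)$ near $t=0$. After
shrinking the cover and choosing $\Delta$ small, the $g_{ij}$ are the
transition maps of a proper submersion $\mathcal Y\to\Delta$ with
central fiber $Y$.

On the $i$-th chart of $\mathcal Y$, use the $i$-th trivialization of
$\exp(t)$ to regard $\cP$ as an $\alpha\exp(t)$-twisted complex
$\cP_i$. By (\ref{eqn:reglue}), $\cP_i$ and $\cP_j$ are isomorphic
locally over $\mathcal Y$. Since $\cP$ is invertible, the complex
$Rp_{Y*}R\sHom(\cP,\cP)$ is the same as for the structure sheaf of the
diagonal. So it has no negative cohomology, and its degree zero
cohomology is $\cO_Y$. The sheaves of morphisms from $\cP_i$ to
$\cP_j$ are therefore line bundles on the overlaps. With their
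composition they present a gerbe on $\mathcal Y$. The vanishing of
negative Ext groups allows us to glue the $\cP_i$ to a complex twisted
by this gerbe \cite[Th\'eor\`eme 3.2.4]{BBD}. At $t=0$ we recover
$\cP$, with its twist $\beta^{-1}$.

The adjunction morphisms compare the two convolutions of this kernel
and its adjoint with the diagonals. Their cones have supports which
are proper over $\Delta$ and miss $t=0$. After shrinking $\Delta$, the
kernel is invertible for all $t$.

Finally, write $\alpha=\alpha_0\exp(b)$ with $b\in K^{0,2}$. The gerbe
$\alpha\exp(t)$ is torsion whenever $b+t$ is the $(0,2)$-part of an
element of $K$. These $t$ are dense, because $K\otimes\mathbb R\to
K^{0,2}$ is surjective. Corollary \ref{cor:moishezon} applies to each
of them. \qed

This completes the proof of Theorem \ref{theo:main}.

\section{An Application}

We now specialize to the question of when a gerbe on a projective
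manifold is equivalent to an ordinary compact complex manifold.

\begin{cor}\label{cor:three}
Let $X$ be projective, and let $\D(Y)\to\D(X,\alpha)$ be a
Fourier-Mukai equivalence. Exactly one of the following holds.
\begin{enumerate}
\item The gerbe $\alpha$ is torsion and $Y$ is Moishezon.
\item The gerbe $\alpha$ is topologically torsion but not torsion.
Then $Y$ is not Moishezon, but it is bimeromorphic to a K\"ahler
manifold and has arbitrarily small Moishezon deformations.
\item The gerbe $\alpha$ is not topologically torsion, and $Y$ is not
bimeromorphic to a K\"ahler manifold.
\end{enumerate}
In the last two cases, a dense Zariski open subset of $Y$ is a torsor
under an abelian scheme whose base and fibers have positive dimension.
\end{cor}

\pf Combine Corollary \ref{cor:moishezon} with Theorem
\ref{theo:main}. If the base or the fiber of the algebraic reduction
were a point, then $Y$ would be Moishezon. \qed

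All three cases occur in the duality of \cite{DP, BB}. Twists of a
nodal elliptic K3 surface with a section give the first two. A primary
Kodaira surface, viewed as a twist of a product of elliptic curves,
gives the third.

The theorem also gives obstructions which no choice of gerbes can
remove.

\begin{cor}
Let $(Y,\beta)$ be a Fourier-Mukai partner of $(X,\alpha)$, with $X$
projective of positive dimension.
\begin{enumerate}
\item The manifold $Y$ has a nonconstant meromorphic function.
\item If $Y$ contains no abelian variety of positive dimension through
its general point, then $Y$ is Moishezon.
\item If $H^3(X,\QQ)$ has no nonzero class of type $(2,1)+(1,2)$, for
instance if $b_3(X)=0$, then $Y$ is bimeromorphic to a K\"ahler
manifold.
\end{enumerate}
\end{cor}

\pf The first two statements follow from Theorem \ref{theo:abelian}.
For the third, the class of $\alpha$ in $H^3(X,\QQ)$ maps to zero in
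$H^3(X,\cO)$, so it has type $(2,1)+(1,2)$. It therefore vanishes, and
Theorem \ref{theo:kahler} applies. \qed

\section{Conclusions and Speculations}

We have assumed throughout that one side is projective. Since
equivalences compose, the results also describe the partners of any
twisted manifold which has a projective partner. They do not cover
manifolds such as a very general K3 surface. For these the twists
$N(j)$ of Lemma \ref{lem:generate} are not available, and we have no
proof of the following.

\begin{con}
The class of pairs consisting of a compact manifold bimeromorphic to a
K\"ahler manifold and a topologically torsion gerbe is closed under
Fourier-Mukai equivalence.
\end{con}

Theorem \ref{theo:abelian} produces an abelian fibration on $Y$. We
expect that when its fibers have positive dimension, $X$ also has an
almost holomorphic fibration with isogenous fibers, but we have not
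proven this. One cannot ask that $\Phi$ itself respect the fibrations.
Composing a Donagi-Pantev equivalence of elliptic K3 surfaces with the
spherical twist in $\cO_Y$ already gives an equivalence which is not
relative over the base.

Finally, when $\alpha$ is not topologically torsion it cannot be
deformed to a torsion gerbe, so Theorem \ref{theo:untwist} has no
direct analogue. It would be interesting to know whether every such
equivalence can still be reglued to an algebraic one, using
translations which are not close to the identity.

\end{document}
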